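\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bz}{\boldsymbol\zeta}\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hur}{Hur}\DeclareMathOperator{\tp}{top}

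\title{Non-vanishing of zeta functions for almost all superelliptic curves over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a prime power $d\ge3$ and any fixed $q\equiv1\pmod d$, the zeta function of $y^d=f(t)$ vanishes at a given complex number for only a proportion $O(n^{-c})$ of the squarefree $f\in\F_q[t]$ of degree $n$. Kim had bounded the upper density by a small negative power of $q$. For arbitrary $d$, we replace Kim's exponent, which is of order $d^{-2}$, by $1/26$. The first result combines Smith's method with a skew-Hermitian form attached to a presentation of a tame Galois group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given an integer $d\ge3$ and a prime power $q\equiv1\pmod d$, write $Q_{n,q}$ for the set of squarefree polynomials of degree $n$ over $\F_q$. For $f\in Q_{n,q}$, let $C_f$ be the smooth projective model of $y^d=f(t)$. For $s\in\mathbb C$, put
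\[
\delta_{d,q}(s;n)=\frac{|\{f\in Q_{n,q}: Z_{C_f}(q^{-s})=0\}|}{|Q_{n,q}|}.
\]
The Katz--Sarnak philosophy predicts the following; see \cite[Conjecture 1]{KPS} for the quadratic analogue.

\begin{conjecture}\label{conj}
For all such $d$, $q$ and $s$, we have $\lim_{n\to\infty}\delta_{d,q}(s;n)=0$.
\end{conjecture}

Kim \cite{Kim} proved two theorems about this family in the limit where first $n$ and then $q$ tends to infinity. One concerns class groups. The other, which is the one we improve, extends work of Ellenberg, Li and Shusterman \cite{ELS} on hyperelliptic curves.

\begin{theorem}[{\cite{Kim}}]
Fix $d\ge3$ and $s\neq0,1$. As $q$ runs over the powers of a fixed $q_0\equiv1\pmod d$,
\[
\limsup_{\substack{n\to\infty\\ \gcd(d,n)=1\text{ or }d\mid n}}\delta_{d,q}(s;n)\ll q^{-1/((138d+62)(d-1))}.
\]
\end{theorem}

When $d$ is a prime power, we show that the left side is $0$ for every $q$, with no restriction on $n$.

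\begin{theorem}\label{thm:A}
Let $d\ge3$ be a prime power, let $q\equiv1\pmod d$, and let $s\in\mathbb C$. There are $C,c>0$, depending on $d,q,s$, such that
\[
\delta_{d,q}(s;n)\le Cn^{-c}\qquad\text{for all }n\ge1.
\]
\end{theorem}

In particular, a fixed nonzero abelian variety over $\F_q$ is an isogeny factor of $\Jac(C_f)$ for only a proportion $O(n^{-c})$ of $f$.

We do not prove Conjecture \ref{conj} when $d$ has two distinct prime factors. Our method needs a character of order $d$ to be trivial modulo some prime, and this fails for such $d$. For all $d$, we obtain an exponent independent of $d$.

\begin{theorem}\label{thm:B}
Fix any integer $d\ge3$ and any $s\in\mathbb C$. As $q$ runs over the powers of a fixed $q_0\equiv1\pmod d$,
\[
\limsup_{n\to\infty}\delta_{d,q}(s;n)\ll q^{-1/26}.
\]
If neither $6$ nor $10$ divides $d$, then $1/26$ may be replaced by $1/10$.
\end{theorem}

For fixed $q$ and $d\ge3$, David, Florea and Lal\'in \cite{DFL} proved that a positive proportion of the order $d$ $L$-functions in this family are nonzero at $s=1/2$. For $d=2$ and $s=1/2$, density one with a power saving in $n$ is due to Koymans, Pagano and Shusterman \cite{KPS} when $q\equiv1\pmod 8$ and $n$ is odd, and to Shen \cite{Shen} for all odd $q$.

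The proof of Theorem \ref{thm:A} belongs to the method of Smith \cite{Smith}, which Koymans and Pagano \cite{KP} extended to class groups of cyclic fields of odd prime degree. Let $d$ be a power of $\ell$. A zero gives an $\ell$-adic solution to a linear system with one equation for each prime factor of $f$. The system is a form of the higher R\'edei matrices of Morishita \cite{Mor}. We show that every few additional $\ell$-adic digits of precision reduce the probability of a solution by a constant factor. The repeated use of Cauchy--Schwarz comes from Koymans and Smith \cite{KS} and from \cite{KPS}, where its higher-dimensional form is credited to Smith. Normalizing cocycles at one ramified prime and keeping only solutions with well-distributed coordinates also appear in \cite{Shen}.

The main difficulty is that the obstruction to lifting a solution may be a diagonal value of a symmetric pairing. For $d=2$ and $s=1/2$, \cite{KPS} treats such values with quartic spin symbols, and \cite{Shen} avoids them because a central zero has even order. For $d\ge3$ no such parity is available. We instead use one identity among the relations of the Galois group to build a skew-Hermitian form over a group ring, in the spirit of Squier's form for the Burau representation. It expresses the variation of the obstruction as a trace, for all $\ell$ and all $s$ at once. When $\ell=2$, the trace can cancel the leading term, and the group ring controls the next one.

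Sections \ref{sec:pres} and \ref{sec:form} construct the presentation and the form. Section \ref{sec:equi} proves a character sum estimate. Sections \ref{sec:first} and \ref{sec:higher} study the linear system, and Section \ref{sec:main} deduces Theorem \ref{thm:A}. Section \ref{sec:general} proves Theorem \ref{thm:B} by the strategy of \cite{ELS,Kim}, using theorems of Landesman--Levy \cite{LL} and Ma \cite{Ma}.

\subsection{Notations}
In Sections \ref{sec:pres}--\ref{sec:main}, $d\ge3$ is a power of a prime $\ell$, and $q\equiv1\pmod d$. A \emph{prime} of $\F_q[t]$ is a monic irreducible polynomial.

Let $E/\Q_\ell$ be a finite extension containing the $d$th roots of unity, with ring of integers $\cO$ and maximal ideal $\lambda$. Fix $u\in\cO^\times\setminus\{1,q\}$ and a $d$th root of unity $\zeta\ne1$, not necessarily primitive. Put $\pi=\zeta-1$. Since $d\ge3$, we have $\pi^2\mid d\mid q-1$. Let $e$ be the order of $u$ modulo $\pi$. Implied constants, and positive constants called $c$, may depend on these data. We take $n$ large.

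Give $\cO\times\cO$ the involution $x\mapsto\bar x$ exchanging the factors, and put
\[
\Tr x=x+\bar x,\qquad \bz=(\zeta,\zeta^{-1}),\qquad \varpi=\bz-1,\qquad U=(u,q/u).
\]
The letter $R$ denotes one of two rings:
\begin{itemize}
\item $\cO\times\cO$;
\item the \emph{congruence order} $\{(x,x'):x\equiv x'\bmod\lambda\}$, allowed only when $\ell=2$ and $u\equiv1\pmod\lambda$.
\end{itemize}
In both cases $R$ contains $\bz$, $U$ and $\lambda\times\lambda$. Let $\cA$ be the subring $\F_\ell[U]$ of the finite ring $R/\varpi$. For all integers $m\ge1$ and $j$,
\begin{equation}\label{eq:dich}
\frac{U^m\bz^j-1}{\varpi}\in R\quad\text{if }e\mid m,\qquad
\frac{\varpi}{U^m\bz^j-1}\in\lambda\times\lambda\quad\text{if }e\nmid m.
\end{equation}
Indeed, the components of $(U^m-1)/\varpi$ are $(u^m-1)/\pi$ and $\zeta u^{-m}(u^m-q^m)/\pi$. They are integral and congruent modulo $\lambda$ if $e\mid m$, and both are nonintegral otherwise.

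\section{A presentation of the Galois group}\label{sec:pres}

Let $S$ be the set of primes of degree at most $n$, with a fixed total order, and let $Z$ be the set of their roots. Consider the maximal pro-$\ell$ extension of $\overline\F_q(t)$ unramified outside $Z\cup\{\infty\}$. Let $\Pi$ and $\cG$ be its Galois groups over $\overline\F_q(t)$ and $\F_q(t)$. The map $\deg:\cG\to\widehat\Z$ sends arithmetic Frobenius to $1$.

For a finite set $T$, take the free profinite group on a letter $\phi$ of degree $1$ and letters $x_z$ ($z\in T$) of degree $0$. Replace the kernel of the degree by its maximal pro-$\ell$ quotient, and call the resulting group $\cF(T)$. Put $\cF=\cF(S)$. Let $\psi_P:\cF\to\Z/d\Z$ send $x_P$ to $1$ and the other generators to $0$.

\begin{lemma}\label{lem:pres}
There are a degree-preserving surjection $\cF\to\cG$ and elements $\omega,y_P\in\cF$ with the following properties, where $x'_P=y_P^{-1}x_P^{q^{\deg P}}y_P$.
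\begin{enumerate}
\item $\cG$ is the quotient of $\cF$ by the relations $x_P=x'_P$ for $P\in S$.
\item $x_P$ and $y_P$ map to an inertia generator and a Frobenius element at a place above $P$. The map $\psi_P$ is the Kummer character of $P$. Also $\deg\omega=0$ and $\psi_P(\omega)=\deg P$.
\item In $\cF$, with products taken in the order of $S$,
\begin{equation}\label{eq:word}
\Big(\prod_Px_P\Big)^{-1}\cdot\omega\phi^{-1}\omega^{-q}\phi\cdot\prod_Px'_P=1.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose one root of each prime, and so regard $S$ as a subset of $Z$. Order $Z$ with $S$ first. By \cite[XIII, 2.12]{SGA}, $\Pi$ is free pro-$\ell$ on inertia generators $x_z$ at places $\mathfrak p_z$ above $z\in Z$, such that $\omega=\prod_zx_z$ generates inertia at a place above $\infty$. At $\infty$, the function $(t-z)/t$ is an $\ell^m$th power for all $m$. Hence $x_z$ acts on $(t-z)^{1/\ell^m}$ as $\omega$ acts on $t^{1/\ell^m}$, and all $x_z$ correspond to one generator of $\Z_\ell(1)$.

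Choose $\phi$ of degree $1$ in the decomposition group of this place above $\infty$, fixing $t^{1/d}$. It then fixes every $P^{1/d}$. Let $\Phi$ be conjugation by $\phi$ on $\Pi$, and choose $w_z\in\Pi$ with $w_z^{-1}\phi\,\mathfrak p_z=\mathfrak p_{z^q}$. Then
\[
\Phi(\omega)=\omega^q,\qquad\Phi(x_z)=w_zx_{z^q}^qw_z^{-1}.
\]
View $\Pi$ as the subgroup of $\cF(Z)$ generated by the $x_z$. The group $\cG=\Pi\rtimes\widehat\Z$ is the quotient of $\cF(Z)$ by the relators $r_z=x_z^{-1}\phi^{-1}\Phi(x_z)\phi$.

Consider the endomorphism of $\cF(Z)$ that fixes $\phi$ and the $x_z$ with $z\in S$, and sends the other $x_z$ to $r_z$. In the Frattini quotient of the kernel of the degree, $r_z=-x_z+\phi^{-1}\cdot x_{z^q}$. So the endomorphism is surjective. It is an automorphism because $\cF(Z)$ is a finitely generated profinite group. Thus the quotient of $\cF(Z)$ by the $r_z$ with $z\notin S$ is $\cF$.

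In $\cF$, put $x'_P=\phi^{-1}\Phi(x_P)\phi$. Substituting the relations along the Frobenius orbit of the chosen root $z$ of $P$ gives $x'_P=y_P^{-1}x_P^{q^{\deg P}}y_P$, where
\[
y_P^{-1}=(\phi^{-1}w_z)(\phi^{-1}w_{z^q})\cdots\qquad(\deg P\text{ factors}).
\]
The element $y_P$ fixes $\mathfrak p_z$ and has degree $\deg P$. This proves (1) and (2). Finally, put $\omega'=\prod_{z\notin S}x_z$. In $\cF$ we have $\omega=(\prod x_P)\omega'$ and $\phi^{-1}\omega^q\phi=(\prod x'_P)\omega'$, which gives (3).
\end{proof}

Let $\Lambda$ be a finite $\Z_\ell$-algebra and $\rho:\cF\to\Lambda^\times$ a character. A \emph{cocycle} is a continuous map $c:\cF\to\Lambda$ with $c(gg')=c(g)+\rho(g)c(g')$. Its values on the generators can be prescribed freely. Write $D_P$, respectively $D_\phi$, for the cocycle equal to $1$ on $x_P$, respectively $\phi$, and to $0$ on the other generators.

\section{A skew-Hermitian form}\label{sec:form}

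Let $\bP=(P_1,\dots,P_r)$ be distinct primes in $S$, of degrees $n_1,\dots,n_r$. Let $\Lambda$ be a commutative $R$-algebra, finite over $\Z_\ell$, with a compatible involution. Let $t_1,\dots,t_r\in\Lambda$ satisfy $t_i^d=t_i\bar t_i=1$. Put $t_0=\bz$ and $t_\infty=\prod_{i\ge1}t_i^{n_i}$. The \emph{standard case} is $\Lambda=R$ with $t_1=\dots=t_r=\bz$.

Take cocycles for the character $\rho=U^{\deg}\prod_{i\ge1}t_i^{\psi_{P_i}}$. Abbreviate $y_i=y_{P_i}$ and $D_i=D_{P_i}$, and put $y_0=\omega$, $D_0=D_\phi$ and $D_{ij}=D_j(y_i)$. For $z=(z_0,\dots,z_r)\in\Lambda^{r+1}$, let $c_z=\sum_j(1-t_j)z_jD_j$. Define $G_\bP(z)=(\xi,\eta,\alpha,\beta)\in\Lambda^{2r+2}$ by
\begin{equation}\label{eq:G}
\xi_i=z_i,\quad\eta_i=\rho(y_i)^{-1}\big(z_i-c_z(y_i)\big)\quad(1\le i\le r),\qquad\alpha=c_z(\phi),\quad\beta=c_z(\omega).
\end{equation}
Under the affine action $g\cdot\xi=\rho(g)\xi+c_z(g)$, the elements $x_{P_i}$ and $x'_{P_i}$ are homotheties with centres $\xi_i$ and $\eta_i$.

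Consider the matrices
\[
\mathsf M(\rho;c',c;h)=\begin{pmatrix}\rho\bar\rho&\rho\overline{c'}&h\\0&\rho&c\\0&0&1\end{pmatrix},\qquad
\mathsf R(t;\xi',\xi)=\mathsf M\big(t;(1-t)\xi',(1-t)\xi;(1-t)\overline{\xi'}\xi\big),
\]
where $t\bar t=1$. In a product, $c$ and $c'$ compose as cocycles, and the corner entry is $h_1+\rho_1\bar\rho_1h_2+\rho_1\overline{c'_1}c_2$. We have
\[
\mathsf R(t;\xi',\xi)=1+(t-1)(\overline{\xi'},1,0)^T(0,1,-\xi).
\]
Hence $\mathsf R$ is multiplicative in $t$, and conjugating it by $\mathsf M(\rho;c',c;h)$ gives $\mathsf R(t;\rho\xi'+c',\rho\xi+c)$.

Given $w=(\xi,\eta,\alpha,\beta)$ and $w'=(\xi',\eta',\alpha',\beta')$ in $\Lambda^{2r+2}$, make the substitutions
\[
x_{P_i}\mapsto\mathsf R(t_i;\xi'_i,\xi_i),\quad x'_{P_i}\mapsto\mathsf R(t_i;\eta'_i,\eta_i),\quad
\phi\mapsto\mathsf M(U;\alpha',\alpha;0),\quad\omega\mapsto\mathsf M(t_\infty;\beta',\beta;0)
\]
in the left side of \eqref{eq:word}, omitting the other primes. Write the result as $\mathsf M(1;\partial w',\partial w;\langle w',w\rangle)$. Then $\partial$ is linear and $\langle\,,\rangle$ is sesquilinear. They depend on $\bP$ only through the degrees and the relative order of the $P_i$. Call $(1-t_i)\xi_i$, $(1-t_i)\eta_i$, $\alpha$, $\beta$ the \emph{translation parts} of $w$.

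\begin{lemma}\label{lem:form}\leavevmode
\begin{enumerate}
\item $\langle w',w\rangle$ equals $\sum_i\big((1-\bar t_i)\overline{\xi'_i}\xi_i+(1-t_i)\overline{\eta'_i}\eta_i\big)$ plus a sesquilinear form in the translation parts of $w'$ and $w$.
\item If $\partial w=0$, then $\langle w,w'\rangle=-\overline{\langle w',w\rangle}$.
\item Both $\partial$ and $\langle\,,\rangle$ vanish on the image of $G_\bP$.
\item In the standard case, $\langle\,,\rangle$ vanishes on
\[
\cL=\{(\xi,\eta,\alpha,\beta)\in R^{2r+2}:\ \xi=\eta,\ (U-1)\beta=(t_\infty-1)\alpha\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the product formula. For the rest, note that the image of $\omega\phi^{-1}\omega^{-q}\phi$ does not depend on the corner entries assigned to $\phi$ and $\omega$. Indeed, $\mathsf M(1;0,0;h)$ commutes with the image of $\omega$, and conjugation by the image of $\phi$ multiplies $h$ by $U\bar U=q$.

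For (2), the map $\mathsf M(\rho;c',c;h)\mapsto\mathsf M(\rho;c,c';\bar cc'-\bar h)$ is multiplicative and sends $\mathsf R(t;\xi',\xi)$ to $\mathsf R(t;\xi,\xi')$. Applying it to the word gives $\langle w,w'\rangle=\overline{\partial w}\,\partial w'-\overline{\langle w',w\rangle}$.

For (3), let $w=G_\bP(z)$ and $w'=G_\bP(z')$. The substitutions for $\phi$ and the $x_{P_i}$, with the other $x_P$ sent to $1$, define a representation of $\cF$. By the conjugation rule and $t_i^q=t_i$, it sends $x'_{P_i}$ to the prescribed matrix. It sends $\omega$ to the prescribed matrix up to the corner entry. Now apply \eqref{eq:word}.

For (4), work in $E\times E$ and put $\xi_\infty=\alpha/(1-U)$ and $\xi'_\infty=\alpha'/(1-U)$. After changing its corner entry, the image of $\omega$ is $\mathsf R(t_\infty;\xi'_\infty,\xi_\infty)$. This commutes with the image of $\phi$ and has order dividing $q-1$. As $\xi=\eta$ and $\xi'=\eta'$, the whole word maps to $1$.
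\end{proof}

In the standard case, a \emph{solution} is a vector $z\in R^{r+1}$ with $z_r=0$ and $G_\bP(z)\in\cL$.

Put $f=P_1\cdots P_r$ and $\psi_f=\sum_i\psi_{P_i}$. The module $T_\ell\Jac(C_f)$ is the Galois group of the maximal unramified abelian pro-$\ell$ extension of $\overline\F_q(C_f)$. The group $\cG$ acts on it through $(\psi_f,\deg):\cG\to\Z/d\Z\times\widehat\Z$, and $\phi$ acts as Frobenius.

\begin{lemma}\label{lem:zero}
Suppose that the character $\zeta^{\psi_f}u^{\deg}$ occurs in $T_\ell\Jac(C_f)\otimes E$. Then there is a solution $z=(v,v')$ over $\cO\times\cO$ with both $v$ and $v'$ nonzero modulo $\lambda$.
\end{lemma}

\begin{proof}
The action is abelian, so this character is a quotient. The cohomology of $\Z/d\Z\times\widehat\Z$ with coefficients in it vanishes, since $\zeta\ne1$. By inflation--restriction, the quotient map extends to an $E$-valued cocycle $c$ on $\cG$. It is not a coboundary, and it vanishes on $x_P$ for $P\nmid f$. Subtract a coboundary to make $c(x_{P_r})=0$, and scale so that $c=-\pi\sum v_jD_j$ with $v\in\cO^{r+1}$ nonzero modulo $\lambda$.

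The relation $x_{P_i}=x'_{P_i}$ gives $\xi_i=\eta_i$ in the first component. The relation $\phi\omega\phi^{-1}=\omega^q$ gives $(u-1)c(\omega)=(\zeta^{\deg f}-1)c(\phi)$ if $\zeta^{\deg f}\ne1$. Otherwise it gives $(u-q)c(\omega)=0$, which implies the same equation. By the Weil pairing, the character $\zeta^{-\psi_f}(q/u)^{\deg}$ also occurs, and it yields $v'$ in the same way.
\end{proof}

\section{Equidistribution of higher residue symbols}\label{sec:equi}

Fix degrees $n_1,\dots,n_r$ with sum $n$. Call an index $i\ge1$ \emph{small} if $n_i<(\log n)^3$, and \emph{large} otherwise. Call it \emph{active} if $e\mid n_i$, and \emph{silent} otherwise. Fix distinct primes $P_i$ at the small indices. At the large indices, choose $P_i$ independently and uniformly among the primes of degree $n_i$.

An error is \emph{negligible} if it is $O(n^{-A})$ for every $A$. Two of the $P_i$ coincide with negligible probability, and $\rho$ and $D_{ij}$ are defined even then.

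Let $a,b$ be distinct large active indices, and let $X$ be a set of $k\ge0$ other large indices. Put $\cA_X=\cA[\epsilon_x:x\in X]/(\epsilon_x^2)$, and let $\tp:\cA_X\to\cA$ take the coefficient of $\prod_x\epsilon_x$. Define
\[
\mu=\tp D_{P_a}(y_{P_b}),\quad\text{computed for the character }U^{\deg}\prod_{x\in X}(1+\epsilon_x)^{\psi_{P_x}}.
\]
It depends only on the primes indexed by $H=X\cup\{a,b\}$.

\begin{proposition}\label{prop:equi}
For each $h\in H$, let $g_h$ be a function of $(P_i)_{i\in H\setminus\{h\}}$ with $|g_h|\le1$. Suppose that $\psi_{P_x}(y_{P_a})$ and $\psi_{P_x}(y_{P_b})$, for $x\in X$, are constant on the support of $\prod_hg_h$. Put $m=\min_{h\in H}n_h$. For every nontrivial additive character $\Psi$ of $\cA$,
\[
\Big|\E\Big[\Psi(\mu)\prod_{h\in H}g_h\Big]\Big|^{2^k}\ll\exp\big(O(k2^k)\big)\,n\,q^{-m/4}.
\]
\end{proposition}

\begin{proof}
We may assume that $g_b$ vanishes unless the $\psi_{P_x}(y_{P_a})$ take their prescribed values, and similarly for $g_a$. Apply Cauchy--Schwarz once for each $x\in X$. This removes $g_x$ and replaces $P_x$ by independent copies $P_x^0,P_x^1$. The left side is then at most the average, over these copies, of
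\begin{equation}\label{eq:bil}
\big|\E_{P,Q}\,A(P)B(Q)\,\Psi(\tp D_P(y_Q))\big|.
\end{equation}
Here $P=P_a$, $Q=P_b$, and $D_P$ is now computed for
\[
\tau=U^{\deg}\prod_x(1+\epsilon_x)^{\psi_{P_x^0}-\psi_{P_x^1}}.
\]
To see that $\tp D_P(y_Q)$ is the alternating sum of the $2^k$ values of $\mu$, compute for the universal character with values in $\cA[(\Z/d\Z)^S]$. A group element $(j_{P'})_{P'\in S}$ contributes $\prod_xj_{P_x}$ to $\mu$, and $\prod_x(j_{P_x^0}-j_{P_x^1})$ to both expressions.

The weights satisfy $|A|,|B|\le1$, and $\tau(y_P)=\tau(y_Q)=1$ on their supports. At a cost $O(k^2nq^{-m})$, assume that the $P_x^0,P_x^1$ form a set $\Sigma$ of $2k$ distinct primes, and that $A$ and $B$ vanish on $\Sigma$.

Partition the support of $A$ according to the tuple $(D_P(y_{P'}))_{P'\in\Sigma}$. There are $\exp(O(k2^k))$ parts. Restrict $A$ to one part, fix a prime $P_*$ in it, and put $c_P=D_P-D_{P_*}$. We check that $c_P$ respects the relations of Lemma \ref{lem:pres}(1).
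\begin{itemize}
\item If $P'\in\Sigma$, then $c_P$ vanishes on $x_{P'}$ and $y_{P'}$.
\item If $P'\notin\Sigma$, then $c_P(x'_{P'})=\tau(y_{P'})^{-1}c_P(x_{P'})$, and either $c_P(x_{P'})=0$ or $\tau(y_{P'})=1$.
\end{itemize}
So $c_P$ factors through $\cG$.

Let $K_\tau$ be the fixed field of $\ker\tau$. Its degree over $\F_q(t)$ is at most $e\ell^k$, and $\chi_P=\Psi\circ\tp\circ c_P$ is a character of its absolute Galois group. For $P\ne P'$ in our part, $\chi_P\overline{\chi_{P'}}$ is tame and unramified outside $\Sigma\cup\{P,P',\infty\}$. It is ramified above $P$, because $(c_P-c_{P'})(gx_Pg^{-1})=\tau(g)$ and the values of $\tau$ span $\cA_X$ additively.

Absorb $\Psi(\tp D_{P_*}(y_Q))$ into $B$ and apply Cauchy--Schwarz in $Q$. Each $y_Q$ in the support of $B$ is a Frobenius element at a place of $K_\tau$ of norm $q^{n_b}$. By positivity, we may extend the sum to all places $\mathfrak Q$ of that norm, choosing a Frobenius element $y_{\mathfrak Q}$ at each. The square of the contribution of our part to \eqref{eq:bil} is therefore
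\[
\ll nq^{-n_b}\,\E_{P,P'}\Big|A(P)A(P')\sum_{\mathfrak Q}\chi_P\overline{\chi_{P'}}(y_{\mathfrak Q})\Big|.
\]
For $P\ne P'$, the Weil bound and Riemann--Hurwitz bound the inner sum by $O((k+1)\ell^knq^{n_b/2})$. For $P=P'$, which has probability $O(nq^{-m})$, the inner sum is $O(\ell^kq^{n_b})$. Take square roots and sum over the parts.
\end{proof}

\section{Solutions modulo $\varpi$}\label{sec:first}

Let $r_0$ be the number of small indices. Let $I$ be the set of large active indices $i<r$, and put $I^+=\{i\in I:n_i\ge\sqrt n\}$. In this section and the next, assume that
\begin{equation}\label{eq:typ}
r\le3\log n,\qquad|I^+|\ge\frac{\log n}{4e},\qquad n_r\ge\sqrt n,\qquad\gcd(n_r,\ell e)=1.
\end{equation}
In the standard case, the equation $\xi_i=\eta_i$ reads $(\rho(y_i)-1)z_i=\varpi\sum_jD_{ij}z_j$. For $1\le i<r$ and $z_r=0$, we divide it to obtain
\begin{equation}\label{eq:sys}
\begin{aligned}
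\frac{\rho(y_i)-1}{\varpi}\,z_i&=\sum_{j=0}^{r-1}D_{ij}z_j&&(i\text{ active}),\\
z_i&=\frac{\varpi}{\rho(y_i)-1}\sum_{j=0}^{r-1}D_{ij}z_j&&(i\text{ silent}).
\end{aligned}
\end{equation}
By \eqref{eq:dich}, the coefficients lie in $R$, and each equation was divided by a divisor of $\varpi$.

Let $M$ be a fixed finite $R/\varpi$-module. For $z=(z_0,\dots,z_{r-1})\in M^r$, let $V(z)$ be the $\cA$-span of the $z_i$ with $i\in I$. Call $z$ \emph{balanced} if every element of $V(z)$ equals $z_i$ for at least $|I^+|/(2|M|)$ indices $i\in I^+$.

\begin{lemma}\label{lem:first}
Consider the vectors $z\in M^r$ that satisfy \eqref{eq:sys}.
\begin{enumerate}
\item Their expected number is $O_M(|M|^{r_0})$.
\item The expected number of unbalanced ones is $O_M(|M|^{r_0}n^{-c})$, with $c$ depending on $M$.
\item Let $M=\cO/\lambda$, through either projection of $R$. The probability that one of them vanishes on $I$, but not on all of $\{1,\dots,r-1\}$, is $O(|M|^{r_0}n^{-c})$.
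\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta_{ij}=D_{ij}\bmod\varpi\in\cA$. For $i,j\ge1$ it depends only on $P_i$ and $P_j$, while $\theta_{i0}=1+U+\dots+U^{n_i-1}$. Also $\rho(y_i)=U^{n_i}\bz^{\psi_f(y_i)}$.

The summand $\psi_{P_r}(y_i)$ of $\psi_f(y_i)$ is the $d$th power residue symbol of $P_r$ modulo $P_i$. By the Weil bound for Dirichlet characters, $(\psi_f(y_i))_{1\le i<r}$ is uniform and independent of $(P_1,\dots,P_{r-1})$, up to a negligible error in total variation. We may therefore treat the $\rho(y_i)$ as fixed. Negligible errors are harmless, since there are only $n^{O(1)}$ vectors $z$.

The factor $\varpi/(\rho(y_i)-1)$ is nilpotent on $M$. So the silent equations determine the silent coordinates from the others. Fix these other coordinates. Put $V=V(z)$, and choose $J\subset I$ of size $O_M(1)$ such that the $z_j$ with $j\in J$ span $V$. Let $\Theta=(\theta_{ij})_{i\in I\setminus J,\,j\in J}$. Let $\Theta'$ consist of all $\theta_{ij}$ with $1\le i,j<r$, other than the entries of $\Theta$ and their transposes.

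Take a nontrivial character of the group in which $\Theta$ lies, and a pair $(i,j)$ at which it is nontrivial. Fix all primes except $P_i$ and $P_j$. The other factors of the character, and the indicator of a given value of $\Theta'$, are products of a function of $P_i$ and a function of $P_j$. Proposition \ref{prop:equi} with $k=0$ bounds the mean of their product with the $(i,j)$ factor by $O(nq^{-(\log n)^3/4})$.

The pair $(\Theta,\Theta')$ takes $\exp(O(\log^2n))$ values. Hence $\Theta$ is uniform and independent of $\Theta'$, up to a negligible error. Given $\Theta'$, the equation at each $i\in I\setminus J$ prescribes $\sum_{j\in J}\theta_{ij}z_j$. These equations all hold with probability at most $|V|^{|J|-|I|}$, plus a negligible error.

There are at most $|M|^{r_0+1}|V|^{|I|}$ choices of the fixed coordinates with $z_i\in V$ for all $i\in I$. By Hoeffding's inequality, some element of $V$ occurs too rarely on $I^+$ for only a proportion $O(n^{-c})$ of them. Summing over $V$ proves (1) and (2).

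In (3), the silent coordinates vanish. So $z$ is supported on $0$ and the small active indices, and there are at most $|M|^{r_0+1}$ candidates. For each candidate, the cocycle $\sum z_jD_j$ factors through $\cG$, as in the proof of Proposition \ref{prop:equi}, and it is ramified at a small prime. The equation at $i\in I$ says that this cocycle vanishes at $y_i$. This is a conjugation-invariant condition, which holds with probability at most $1/\ell+o(1)\le2/3$ by the effective Chebotarev theorem. These events are independent over $i\in I$.
\end{proof}

For $L\ge1$, put $\cN_L=\Tr(\varpi^{L+1}R)+\varpi^{L+2}R$.

\begin{definition}\label{def:adm}
A vector $z\in R^{r+1}$ with $z_r=0$ is \emph{admissible} if both of the following hold.
\begin{itemize}
\item We have $z_x\in\varpi R$ for at least $|I^+|/(2|R/\varpi|)$ indices $x\in I^+$.
\item There are distinct $a,b\in I^+$ such that, for all $L\equiv\ell+1\pmod2$, the additive map
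\begin{equation}\label{eq:signal}
\cA\to R/\cN_L,\qquad\theta\mapsto\Tr(\varpi^L\bar z_bz_a\theta)
\end{equation}
is nonzero.
\end{itemize}
These conditions depend only on $z$ modulo $\varpi$.
\end{definition}

\begin{proposition}\label{prop:adm}
There is a constant $B$ such that, outside an event of probability $O(B^{r_0}n^{-c})$, the hypothesis of Lemma \ref{lem:zero} implies that there is an admissible solution over one of the rings $R$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:first}, we may assume for each ring $R$ that every solution is balanced modulo $\varpi$, and that the events in part (3) do not occur. Since $0\in V(z)$, the first condition of Definition \ref{def:adm} then holds for every solution.

Take $z=(v,v')$ from Lemma \ref{lem:zero}. Besides \eqref{eq:sys}, it satisfies $\sum_jD_{rj}z_j=0$. The coefficient $D_{r0}$ is a unit, because $\gcd(n_r,\ell e)=1$. Consequently:
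\begin{itemize}
\item[$(*)$] a vector over $\cO/\lambda$ that satisfies these $r$ equations and vanishes on $I$ is zero.
\end{itemize}
In particular, neither $v$ nor $v'$ vanishes modulo $\lambda$ on $I$.

\emph{Case 1: $\ell$ is odd, or $u\not\equiv1\pmod\lambda$.} Take $R=\cO\times\cO$. A group is not the union of two proper subgroups, so $V(z)$ contains a unit. Choose distinct $a,b\in I^+$ with $z_a$ and $z_b$ both congruent to it. The first component of $\Tr(\varpi^L\bar z_bz_aU^j)$ is
\[
\pi^Lv_av'_a\big(u^j+(-1)^Lu^{-j}\big)\pmod{\pi^L\lambda}.
\]
If $\ell$ is odd, then $L$ is even and we take $j=0$. If $\ell=2$, we take $j=1$. In both cases we get $\pi^L$ times a unit, whereas $\cN_L\subset\varpi^{L+1}R$.

\emph{Case 2: $\ell=2$, $u\equiv1\pmod\lambda$, and $v,v'$ are not proportional modulo $\lambda$ on $I$.} Again take $R=\cO\times\cO$. By balance, there are $a,b\in I^+$ with $v_av'_b+v'_av_b$ a unit. They are distinct, and $\theta=1$ works as above.

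\emph{Case 3: $\ell=2$, $u\equiv1\pmod\lambda$, and $v,v'$ are proportional modulo $\lambda$ on $I$.} Scale $v'$ so that $v'\equiv v$ on $I$. The coefficients of our equations lie in the congruence order, so $(*)$ applies to $v-v'$. Thus $z$ is a solution over the congruence order, which we take as $R$.

Choose distinct $a,b\in I^+$ with $z_a$ a unit and $z_b\equiv z_a\pmod{\varpi R}$. For $L$ odd, the image of $\theta=1$ is represented by $\Tr(\varpi^L\bar z_az_a)$, whose components equal $\pi^Lv_av'_a(1-\zeta^{-L})$. This is $\pi^{L+1}$ times a unit. On the other hand, for $(x,x')\in R$, the components of $\Tr(\varpi^{L+1}(x,x'))$ equal $\pi^{L+1}(x+\zeta^{-L-1}x')$, which lies in $\pi^{L+1}\lambda$. So every element of $\cN_L$ has components in $\pi^{L+1}\lambda$, and \eqref{eq:signal} is nonzero.
\end{proof}

\section{Solutions modulo higher powers of $\varpi$}\label{sec:higher}

Fix $R$ and the class $\mathbf z$ modulo $\varpi^2$ of an admissible vector. Let $\cE_m(\mathbf z)$ be the event that the $P_i$ are distinct and that, in the standard case,
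\[
G_\bP(z)\in\cL+\varpi^mR^{2r+2}\quad\text{for some }z\in\mathbf z\text{ with }z_r=0.
\]

\begin{proposition}\label{prop:step}
There is $c_0>0$ such that, for $8\le L\le c_0\log n$ with $L\equiv\ell+1\pmod2$,
\[
\Pr\big(\cE_{L+2}(\mathbf z)\big)\le\ell^{-1}\Pr\big(\cE_{L-1}(\mathbf z)\big)+\exp(-n^{1/3}).
\]
\end{proposition}

Take $a,b$ from Definition \ref{def:adm}. For $c_0$ small, we have $d^L\le n^{1/20}$, and there is a set $X\subset I^+\setminus\{a,b\}$ of $L-2$ indices at which $\mathbf z$ is divisible by $\varpi$. Put $H=X\cup\{a,b\}$ and fix the primes outside $H$. We apply Section \ref{sec:form} to
\[
\Lambda=(R/\varpi^{L+2})[t_h:h\in H]/(t_h^d-1),\qquad \bar t_h=t_h^{-1},\qquad t_j=\bz\ \text{ for }j\notin H.
\]
\emph{Specialization} means setting every $t_h=\bz$. It recovers the standard case modulo $\varpi^{L+2}$.

Call two tuples of distinct primes \emph{equivalent} if they have the same
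\begin{enumerate}
\item[(a)] relative order of the $P_i$;
\item[(b)] values $\psi_{P_j}(y_i)$, for $1\le i,j\le r$;
\item[(c)] values $D_{ij}|_{t_h=1}$, for $0\le i,j\le r$ and $h\in H\setminus\{i,j\}$.
\end{enumerate}

\begin{lemma}\label{lem:key}
Let $\bP$ and $\bQ$ be equivalent. Then $G_\bP\equiv G_\bQ\pmod{\varpi^{L-1}}$ in the standard case. If both tuples lie in $\cE_{L+2}(\mathbf z)$, then $\mu(\bQ)-\mu(\bP)$ lies in the kernel of \eqref{eq:signal}.
\end{lemma}

\begin{proof}
\emph{Step 1: divisibility.} For $T\subset H$, put $\fb_T=\prod_{h\in T}(t_h-1)\Lambda$. This is the set of elements killed by each substitution $t_h=1$ with $h\in T$. By (c),
\[
F_{ij}:=D_{ij}(\bQ)-D_{ij}(\bP)\in\fb_{H\setminus\{i,j\}}.
\]
Let $w_j$ be the image under $G_\bP$ of the $j$th basis vector, and let $w_j+\delta_j$ be its image under $G_\bQ$. By \eqref{eq:G} and (b), the only nonzero coordinates of $\delta_j$ are
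\[
\eta_l=-\rho(y_l)^{-1}(1-t_j)F_{lj}\quad(1\le l\le r),\qquad\beta=(1-t_j)F_{0j}.
\]
They specialize into $\varpi^{L-1}R$, which proves the first assertion.

By (a), both tuples have the same form $\langle\,,\rangle$. Put $\Delta_{ij}=\langle w_i,\delta_j\rangle$. All translation parts of $\delta_j$ lie in $(1-t_j)\fb_{H\setminus\{j\}}$. Modulo $1-t_i$, the translation parts of $w_i$ vanish, and so do its coordinates $\eta_l$, except for $\eta_i\equiv\rho(y_i)^{-1}$ when $i\ge1$. Lemma \ref{lem:form}(1) gives
\begin{equation}\label{eq:Delta}
\Delta_{ij}\equiv-q^{-n_i}(1-t_i)(1-t_j)F_{ij}\pmod{(1-t_i)(1-t_j)\fb_{H\setminus\{j\}}},
\end{equation}
where the right side is read as $0$ if $i=0$. In particular, $\Delta_{ij}\in(1-t_i)(1-t_j)\fb_{H\setminus\{i,j\}}$. After specialization, $\Delta_{ij}$ is therefore divisible by
\begin{itemize}
\item $\varpi^L$ in all cases;
\item $\varpi^{L+1}$ unless $i,j$ are distinct elements of $H$;
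\item $\varpi^{L+2}$ if $i,j\notin H$.
\end{itemize}

Write $F_{ba}=Y\prod_{x\in X}(t_x-1)$. Reduce modulo $\varpi$, set $t_a=t_b=1$, and set $t_x=1+\epsilon_x$. This shows that $Y$ specializes to $\mu(\bQ)-\mu(\bP)$ modulo $\varpi$. By \eqref{eq:Delta}, after specialization,
\begin{equation}\label{eq:ba}
\Delta_{ba}\equiv-\varpi^L\big(\mu(\bQ)-\mu(\bP)\big)\pmod{\varpi^{L+1}}.
\end{equation}

\emph{Step 2: symmetry.} Expanding $\langle w_i+\delta_i,w_j+\delta_j\rangle=0$ with Lemma \ref{lem:form}(2) and (3) gives
\[
\Delta_{ij}-\overline{\Delta_{ji}}=-\langle\delta_i,\delta_j\rangle.
\]
Fix $x\in X$, and let $\mathfrak a$ be the ideal generated by the $t_h-1$ with $h\in H\setminus\{x\}$. The coordinates of each $\delta_j$ lie in $\mathfrak a^{L-3}$. Since $2L-6\ge L+2$,
\begin{equation}\label{eq:herm}
\Delta_{ij}\equiv\overline{\Delta_{ji}}\pmod{\mathfrak a^{L+2}}.
\end{equation}
So the specialization of $\Delta$ is a Hermitian matrix over $R/\varpi^{L+2}$.

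\emph{Step 3: the diagonal.} Let $i\in\{a,b\}$. The element $\Delta_{ii}$ vanishes at $t_x=1$, so
\[
\Delta_{ii}=\sum_{m=1}^{d-1}Y_m(t_x^m-1)
\]
with $Y_m$ free of $t_x$. Each $Y_m$ lies in $(1-t_i)^2\fb_{H\setminus\{i,x\}}$, and so specializes into $\varpi^LR$. Comparing coefficients of $t_x^m$ in \eqref{eq:herm} shows that $Y_{d-m}$ and $\overline{Y_m}$ have the same specialization.

For $m\ne d/2$, the terms $m$ and $d-m$ thus add up to an element of $\Tr(\varpi^{L+1}R)$. If $d$ is even, then $\bz^{d/2}-1$ is $0$ or $-2$, and it is $-2$ only if $\zeta$ has order $d\ge4$. In either case it lies in $\varpi^2R$, so the term $m=d/2$ lies in $\varpi^{L+2}R$. Hence $\Delta_{ii}$ specializes into $\cN_L$.

\emph{Step 4: conclusion.} Now specialize throughout. Let $z,z'\in\mathbf z$ witness $\cE_{L+2}(\mathbf z)$ for $\bP$ and $\bQ$. By Lemma \ref{lem:form}(3) and (4),
\[
\sum_{i,j}\bar z_i\Delta_{ij}z'_j\equiv\langle G_\bP(z),G_\bQ(z')\rangle\equiv0\pmod{\varpi^{L+2}}.
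\]
We may replace $z'$ by $z$, since $z'\equiv z\pmod{\varpi^2}$ and $\varpi^L\mid\Delta$.

Every diagonal term lies in $\cN_L$. For $i\in\{a,b\}$ this follows from Step 3, as $\bar z_iz_i$ is fixed by the involution. For the other $i$, it follows from Step 1 and the choice of $X$. The off-diagonal terms pair up into traces $\Tr(\bar z_i\Delta_{ij}z_j)$. Again by Step 1 and the choice of $X$, these lie in $\cN_L$ unless $\{i,j\}=\{a,b\}$. Therefore $\Tr(\bar z_b\Delta_{ba}z_a)\in\cN_L$, and \eqref{eq:ba} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Since $\log|\Lambda|\ll Ld^L$, there are at most $\exp(n^{1/10})$ equivalence classes. Each pairwise comparison in (a), and each value in (b) or (c), is independent of at least one $P_h$ with $h\in H$. So the indicator of a class $\mathcal C$ is a product $\prod_hg_h$ as in Proposition \ref{prop:equi}. As $2^{L}\le n^{1/20}$ and $n_h\ge\sqrt n$, we get
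\[
|\E[1_{\mathcal C}\Psi(\mu)]|\le\exp(-n^{2/5})\qquad\text{for all }\Psi\ne1.
\]
By Lemma \ref{lem:key}, $\cE_{L-1}(\mathbf z)$ is a union of classes. Within each of them, $\cE_{L+2}(\mathbf z)$ confines $\mu$ to one coset of a proper subgroup of $\cA$. Fourier inversion bounds the probability of that intersection by $\Pr(\mathcal C)/\ell+\exp(-n^{2/5})$. Sum over the classes and average over the primes outside $H$.
\end{proof}

\section{Vanishing of zeta functions when $d$ is a prime power}\label{sec:main}

\begin{lemma}\label{lem:anat}
Let $f$ be a uniformly random monic squarefree polynomial of degree $n$. With probability $1-O(n^{-c})$, its prime factors can be indexed so that \eqref{eq:typ} holds. For fixed $B\ge1$, we have $\E[B^{r_0}]\ll(\log n)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $0\le a_m\le B$ and $g(f)=\prod_{P\mid f}a_{\deg P}$. Write $n=\sum_{P\mid f}\deg P$ and $f=Ph$. There are at most $q^m/m$ primes of degree $m$, so, summing over monic squarefree polynomials,
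\[
n\sum_{\deg f=n}g(f)\le Bq^n\sum_{\deg h<n}g(h)q^{-\deg h}\le Bq^n\exp\Big(\sum_{m\le n}\frac{a_m}m\Big).
\]
Hence $\E[g]\ll_B\exp(\sum_{m\le n}(a_m-1)/m)$. Apply this four times, with $a_m=1$ where it is not specified.
\begin{itemize}
\item Take $a_m=2$ for all $m$. Then $r>3\log n$ has probability $O(n^{1-3\log2})$.
\item Take $a_m=1/2$ for $m\ge\sqrt n$ divisible by $e$. Having at most $1+(\log n)/(4e)$ factors of such degrees has probability $O(n^{(\log2-1)/(4e)})$.
\item Take $a_m=0$ for $m\ge\sqrt n$ prime to $\ell e$. Having no factor of such a degree has probability $O(n^{-c})$.
\item Take $a_m=B$ for $m<(\log n)^3$. This gives the last assertion.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $Z_{C_f}(q^{-s})=0$, then $q^s$ is a Frobenius eigenvalue of $C_f$. We may therefore assume that $q^s$ is a Weil $q$-number, and we embed it in a field $E$ as above. Multiplying $f$ by a constant multiplies each eigenvalue by a $d$th root of unity. So it suffices to treat monic $f$ and each of the $d$ numbers $u$ with $u^d=q^{ds}$. These are units different from $1$ and $q$.

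The group $\Z/d\Z$ has no invariants on $T_\ell\Jac(C_f)$. Hence, if $u$ is an eigenvalue, the hypothesis of Lemma \ref{lem:zero} holds for some $\zeta\ne1$. Fix $\zeta$.

Condition on the degrees of the prime factors of $f$, assumed to satisfy \eqref{eq:typ}, and on the small factors. Up to a negligible error, this is the model of Section \ref{sec:equi}. Iterate Proposition \ref{prop:step}, increasing $L$ by $4$ each time. For each admissible class $\mathbf z$,
\[
\Pr(\mathbf z\text{ contains a solution})\ll n^{-c}\Pr\big(\cE_3(\mathbf z)\big)+\exp(-n^{1/3}).
\]
If $\cE_3(\mathbf z)$ holds, then $\mathbf z$ satisfies \eqref{eq:sys} modulo $\varpi^2$. Since $\varpi R/\varpi^2R\cong R/\varpi$, the number of such $\mathbf z$ is at most the square of the number of vectors satisfying \eqref{eq:sys} modulo $\varpi$. Lemma \ref{lem:first}(1), with $M=(R/\varpi)^2$, gives
\[
\sum_{\mathbf z}\Pr\big(\cE_3(\mathbf z)\big)\ll|R/\varpi|^{2r_0}.
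\]
There are $n^{O(1)}$ classes $\mathbf z$ and at most two rings $R$. With Proposition \ref{prop:adm}, the conditional probability that $\zeta^{\psi_f}u^{\deg}$ occurs is thus $O(B^{r_0}n^{-c})$ for a constant $B$. Average using Lemma \ref{lem:anat}.
\end{proof}

\section{Orbits of the Burau representation and general $d$}\label{sec:general}

In this section, $\ell\ge7$ is a prime and $\zeta\in\F_\ell^\times$ has order $m\ge2$. The braid group $B_n$ acts on $\F_\ell^n$ by the unreduced Burau representation,
\[
\sigma_i(a)=a+(a_i-a_{i+1})(\mathbf e_{i+1}-\zeta\mathbf e_i).
\]
This is the Hurwitz action on tuples from the conjugacy class $\{(a,\zeta)\}$ of $\F_\ell\rtimes\langle\zeta\rangle$. It fixes constant vectors and preserves the \emph{boundary} $\sum_i\zeta^{i-1}a_i$.

\begin{lemma}\label{lem:orb}
Put $n_0=3$ if $m\notin\{3,4,6,10\}$, and $n_0=m+1$ otherwise. For $n\ge n_0$, the group $B_n$ is transitive on the nonconstant vectors with a given boundary.
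\end{lemma}

\begin{proof}
First let $n=n_0$. As $\zeta^n\ne1$, the space is the direct sum of the constants and the hyperplane $V$ of boundary zero. We need transitivity on $V\setminus\{0\}$. The module $V$ is absolutely irreducible: a nonconstant vector generates some $\mathbf e_{i+1}-\zeta\mathbf e_i$, and each of these generates its neighbours.

Suppose $n_0=3$. If $m=2$, the two generators are transvections generating $\mathrm{SL}_2(\F_\ell)$. Otherwise they do not commute, and their projective order is the order of $-\zeta$, which is at least $7$. So the projective image is not cyclic, dihedral, $A_4$, $S_4$ or $A_5$. By Dickson's classification, the image contains $\mathrm{SL}_2(\F_\ell)$.

Suppose $n_0=m+1$ with $m\ge3$. The full twist on the first $m$ strands adds $(1-\zeta)\sum_{i\le m}\zeta^{i-1}a_i$ to each of $a_1,\dots,a_m$. It is a transvection of $V$. Let $\Gamma$ be its normal closure. By Clifford's theorem, $V$ is a sum of simple $\Gamma$-modules of equal dimension, and this dimension is at least $2$ because $\Gamma$ contains a transvection. As $\sigma_i-1$ has rank one, $\sigma_i$ cannot move an isotypic component. So $V$ is isotypic, and the transvection forces it to be simple. An irreducible group generated by transvections over an odd prime field is $\mathrm{SL}(V)$ or $\mathrm{Sp}(V)$ \cite{McL}. Both are transitive on $V\setminus\{0\}$.

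To pass from $n$ to $n+1$, braid a nonconstant vector so that its last $n$ entries are nonconstant. By induction, we may alter these so that $a_{n+1}=0$ and $a_2\notin\{0,a_1\}$, using $a_3$ to keep the boundary. Now apply the inductive hypothesis to the first $n$ entries.
\end{proof}

Let $\Hur_n$ be the cover of the configuration space of $n$ points in $\mathbb C$ given by the $B_n$-set $\F_\ell^n$. Our conjugacy class is non-splitting in the sense of \cite{EVW}, since any two of its elements generate the group. We use three results on rational homology.
\begin{enumerate}
\item[(i)] For some $D\ge1$, multiplication by $\mathbf U=\sum_g[g]^{mD}$, summed over the class, is an isomorphism on $H_i(\Hur_n)$ for $n$ large in terms of $i$. Also $\dim H_i(\Hur_n)\le(2\ell)^n$, by the cell count of \cite[Proposition 2.5]{EVW}. See \cite[Theorem 6.1]{EVW}.
\item[(ii)] For $n$ large in terms of $i$, every component of $\Hur_n$ has $i$th Betti number $1$ if $i\le1$, and $0$ otherwise \cite{LL}.
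\item[(iii)] Given (i), suppose that $\mathbf U$ is surjective on $H_0(\Hur_{N-1})$ and bijective on $H_0(\Hur_n)$ for all $n\ge N$, where $N\ge2$. Then it is bijective on $H_i(\Hur_n)$ for $n\ge i(N+1)+N$ \cite[Corollary 1.6]{Ma}.
\end{enumerate}
By Lemma \ref{lem:orb}, for $n\ge n_0$ the matrix of $\mathbf U$ on $H_0$ is triangular. Its diagonal entries are $1$ on constant vectors and $\ell$ on the other orbits. So, for any $N\ge n_0+1$,
\begin{equation}\label{eq:van}
H_i(\Hur_n)=0\qquad\text{for }2\le i\le\frac{n-N}{N+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $N=4$ if neither $6$ nor $10$ divides $d$, and $N=12$ otherwise. Put $\gamma=1/(2N+2)$. We may assume that $q_0^s$ is an algebraic integer and a unit away from $q_0$. As before, it suffices to treat monic $f$ and each $u$ with $u^d=q^{ds}$.

For large $q$, Chebotarev's theorem gives a prime $\ell\nmid dq$ with $q^\gamma/8\le\ell\le q^\gamma/4$ that splits completely in $\Q(q_0^s,\mu_d)$. Embed this field in $\Q_\ell$. If $u$ is a Frobenius eigenvalue of $C_f$, then for some $m\mid d$ with $m\ge2$, it occurs in a faithful $\mu_m$-eigenspace of the Jacobian $J$ of $y^m=f(t)$. By Theorem \ref{thm:A}, we may ignore $m=3,4$. Then $N\ge n_0+1$.

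Fix $m$ and the eigenvalue $\zeta\in\F_\ell$ of a generator of $\mu_m$. Let $Y_n$ be the finite \'etale cover of the space of monic squarefree polynomials whose fibre consists of the nonzero $\zeta$-equivariant maps $J[\ell]\to\F_\ell$. Over $\mathbb C$, its fibre is the set of nonconstant vectors of boundary zero, with vectors identified when they differ by a constant. So $Y_n(\mathbb C)$ is finitely covered by one component of $\Hur_n$, and its Betti numbers $b_i$ are at most those of that component. The Betti numbers over $\overline\F_q$ are the same, by the comparison in \cite[Section 7]{EVW}.

The pairs consisting of $f$ and such a map, on which Frobenius acts with eigenvalue $u\bmod\ell$, are the $\F_q$-points of a twist of $Y_n$. By the trace formula, Deligne's bounds, (i), (ii) and \eqref{eq:van}, their number for large $n$ is at most
\[
\sum_ib_iq^{n-i/2}\le q^n\Big(1+q^{-1/2}+n(2\ell)^nq^{-\gamma(n-N)}\Big)\le(2+o(1))\,q^n.
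\]
Every $f$ under consideration contributes at least $\ell-1$ pairs. The upper density of such $f$ is therefore $O(1/\ell)=O(q^{-\gamma})$.
\end{proof}

\end{document}
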